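\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\cl{\mathcal{L}}
\def\cq{\mathcal{Q}}
\def\fS{\mathfrak{S}}
\def\fm{\mathfrak{m}}
\def\fd{\mathfrak{d}}
\def\lle{\preccurlyeq}
\def\one{\mathbf{1}}
\def\Fb{F^{\flat}}
\def\Fs{F^{\sharp}}

\begin{document}

\title{Representing an integer as a prime plus the product of two factors below $n^{2/5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that each sufficiently large integer $n$ equals $p+ab$ with $p$ prime and $a,b\le p^{2/5}$. Heath-Brown, and later Baker and Harman, had the exponent $\frac12-\delta$ with an unspecified $\delta>0$. For $a,b\le n^{9/20+\epsilon}$ we give an asymptotic formula for the number of representations. We do the same for the Hardy--Littlewood equation $n=p+u^2+v^2$ with $u^2+v^2\le n^{9/10+\epsilon}$. The proofs count primes, on average, in progressions with far fewer than $n^{1/2}$ terms.

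\vskip6pt\noindent
MSC (2020): 11N13, 11P32 (Primary); 11L05, 11N36 (Secondary).
\end{abstract}

\section{Introduction}
A problem of M. Car asks how small the positive integers $a,b$ can be taken in
\begin{equation}\label{main}
n=p+ab,
\end{equation}
where $n$ is large and $p$ is prime. Heath-Brown \cite{HB81} obtained $\max(a,b)\le p^{\frac12-\delta}$ for some small $\delta>0$, together with $ab\le n^{\frac34+\epsilon}$. Baker and Harman \cite{BH} reduced the second bound to $n^{0.55+\epsilon}$, again leaving $\delta$ unspecified. Our concern is the size of the factors themselves.

\begin{theorem}\label{T1}
Every large integer $n$ has a representation \eqref{main} with
\[
\max(a,b)\le p^{2/5}.
\]
\end{theorem}

Here $ab$ may be nearly $n^{4/5}$, so the theorem does not contain that of \cite{BH}. An exponent below $\frac14$ would give prime gaps smaller than the square root. The range between $\frac14$ and $\frac25$ is left open.

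For somewhat larger factors we can count the representations. Put $\cl=\log n$ and let $\tau$ be the divisor function. When $\chi$ is the constant function $1$ or the non-principal character $\chi_4$ modulo $4$, let
\[
\fS_\chi(n)=\prod_{p\mid n}\Bigl(1-\frac{\chi(p)}p\Bigr)\prod_{p\nmid n}\Bigl(1+\frac{\chi(p)}{p(p-1)}\Bigr)\gg\frac1{\log\cl}.
\]

\begin{theorem}\label{T2}
Let $\frac9{10}<\theta<1$, $H=n^\theta$ and $A>0$.

\smallskip\noindent
(i) The number of solutions of \eqref{main} with $a,b\le H^{1/2}$ is
\[
\fS_1(n)H\cl^{-1}+O(H\cl^{-A}).
\]
(ii) The number of solutions of $n=p+u^2+v^2$ with $u,v\in\mathbb Z$, $u^2+v^2\le H$ is
\[
\pi\fS_{\chi_4}(n)H\cl^{-1}+O(H\cl^{-A}).
\]
(iii) We have
\[
\sum_{n-H\le p<n}\tau(n-p)=\theta\,\fS_1(n)H+O\bigl(H\cl^{-1}(\log\cl)^2\bigr).
\]
\end{theorem}

For $\theta=1$, parts (ii) and (iii) are the problems of Hardy--Littlewood and of Titchmarsh; see Hooley \cite{Ho}, Linnik \cite{Li}, Fouvry \cite{Fo}, Bombieri, Friedlander and Iwaniec \cite{BFI}, Drappeau \cite{Dr}, and Assing, Blomer and Li \cite{ABL}. We know of no earlier asymptotic formula with $\theta<1$. For the related primes $u^2+v^2+1$, Matom\"aki \cite{Ma} has a lower bound in intervals of length $x^{10/11}$. The recent Poisson--Dirichlet law for $p-1$ \cite{OAI} concerns long intervals.

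The difficulty is that, for fixed $a$, the numbers $n-ab$ form a progression with fewer than $n^{1/2}$ terms. Bombieri's theorem in intervals of length $H$ \cite{HI,PPS} stops at moduli $Hn^{-1/2}$. So does the estimate given by the generalized Riemann hypothesis, whose recently announced proof \cite{Al} we do not use. The auxiliary result behind Theorem \ref{T1} passes this point.

\begin{theorem}\label{T3}
Fix $\frac34\le\theta<1$, $0<\omega<\frac1{84}$, an integer $J\ge5/(\frac1{84}-\omega)$, and a real smooth function $w$ supported in $[\frac12,1]$. Put
\[
H=n^\theta,\qquad Q=Hn^{-\frac12+\omega},\qquad P=Q^{1/J},\qquad W(x)=w\Bigl(\frac{n-x}H\Bigr).
\]
Let $n_0$ be an integer with $|n_0|\le n^2$ and $W(n_0)=0$. Let $\cq$ be the set of products $p_1\cdots p_J$ with $2^{i-1}P<p_i\le2^iP$ and $p_i\nmid n_0$. Then
\[
\sum_{q\in\cq}\Bigl|\sum_{x\equiv n_0\,(q)}\Lambda(x)W(x)-\frac1q\sum_x\Lambda(x)W(x)\Bigr|\ll HP^{-1/5}.
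\]
\end{theorem}

This is a short interval version of the theorem of Zhang \cite{Zh}, and we follow the dispersion argument as refined by Polymath \cite{Pol}. The short interval produces an archimedean phase, which we treat as one more factor of the modulus. As a result we keep the whole gain $\frac1{84}$ that \cite{Pol} obtains for long intervals without Deligne's theorems.

Theorem \ref{T3} is proved in sections 2 and 3. Sections 4 to 6 are independent of these and derive Theorem \ref{T2} from the Kuznetsov formula. In section 7 we deduce Theorem \ref{T1} from Theorem \ref{T3}. There we remove large prime factors by an upper bound sieve, as Pomerance \cite{Pom} did for shifted primes.

We write $k\sim K$ for $K/2<k\le K$, and $U\lle V$ if $U\ll_\eta n^\eta V$ for every $\eta>0$. A quantity is \emph{negligible} if it is $O(n^{-100})$. The letter $B$ denotes a constant which may change from line to line. As usual $e(x)=e^{2\pi ix}$, $\bar k$ is the inverse of $k$ to the relevant modulus, and $c_q(y)$ and $S(h,l;m)$ are Ramanujan and Kloosterman sums.

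\section{An Exponential Sum}
We need a hybrid form of Heath-Brown's $q$-analogue of van der Corput's method \cite{HB78}.

\begin{lemma}\label{vdc}
Let $(q_1,q_2)=1$, with $q_1\le K\le n$ and $q_2\le n$ squarefree. Let $1\le T_0\le K$, and let $z$ be real with $|z|\le KT_0$. Suppose that $G$ has period $q_1$ and $|G|\le1$. Let
\[
F(k)=\prod_{p\mid q_2}\one_{p\nmid k+b_p}\,e\Bigl(\frac{a_p\overline{(k+b_p)}}p\Bigr),\qquad p\nmid a_p.
\]
Then
\[
\sum_{k\sim K}G(k)F(k)e(z/k)\lle(Kq_1)^{\frac12}+K^{\frac12}(q_2T_0)^{\frac14}+Kq_2^{-\frac14}.
\]
\end{lemma}

\begin{proof}
Let $N=[K/q_1]$. Replace $k$ by $k+tq_1$, average over $1\le t\le N$, and remove $G(k)$ by Cauchy's inequality. The square of the sum is then
\begin{equation}\label{weyl}
\ll Kq_1+\frac KN\sum_{0<t<N}\Bigl|\sum_{k,\,k+tq_1\sim K}F_t(k)e(g_t(k))\Bigr|,
\end{equation}
where $F_t(k)=F(k+tq_1)\overline{F(k)}$ and $g_t(k)=z/(k+tq_1)-z/k$.

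Put $d=(t,q_2)$. Weil's bound for rational functions at the primes $p\nmid t$, and direct evaluation at the primes $p\mid t$, give
\[
\sum_{k\bmod q_2}F_t(k)e(-bk/q_2)\lle q_2^{\frac12}(b,d)^{\frac12}.
\]
So for real $\alpha$ and an interval $I$ of length $|I|\ge1$,
\begin{align*}
\sum_{k\in I}F_t(k)e(\alpha k)&\lle q_2^{-\frac12}\sum_{b\bmod q_2}(b,d)^{\frac12}\min\bigl(|I|,\|\alpha+b/q_2\|^{-1}\bigr)\\
&\lle q_2^{-\frac12}\sum_{f\mid d}f^{\frac12}\Bigl(|I|+\frac{q_2}f\Bigr)\lle q_2^{\frac12}+|I|(d/q_2)^{\frac12}.
\end{align*}
We have $g_t''\ll T_0K^{-2}$. On an interval of length $KT_0^{-1/2}$, therefore, $g_t$ differs from a linear function by a function of variation $O(1)$. By partial summation on $O(T_0^{1/2})$ such intervals, the inner sum in \eqref{weyl} is $\lle(q_2T_0)^{1/2}+K(d/q_2)^{1/2}$. Since $\sum_{0<t<N}(t,q_2)\lle N$, the lemma follows.
\end{proof}

\section{Primes in Short Progressions}
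We keep the notation of Theorem \ref{T3} and put
\[
T=n/H\le n^{\frac14},\qquad\Omega=n^\omega,\qquad Z=\Omega P^5.
\]
The condition on $J$ gives $Z^{84}\le n$. Write
\[
E(f;q)=\sum_xf(x)W(x)\Bigl(\one_{x\equiv n_0\,(q)}-\frac1q\Bigr).
\]

\begin{lemma}\label{bil}
Let $\alpha_m,\beta_k\lle1$ be supported on $m\sim M$, $k\sim K$, where $MK\asymp n$ and $n^{1/3}\ll K\le M$. Then
\[
\sum_{q\in\cq}|E(\alpha*\beta;q)|\lle HP^{-\frac14}.
\]
\end{lemma}

\begin{proof}
Since $K/T\gg Z^7$, there is a power $S=P^i$, $i\ge0$, such that $Y=K/(ST)$ lies in $[P^2,P^3)$. Then
\[
R=Q/S=\Omega Yn^{\frac12}K^{-1}\gg\Omega Y.
\]
Write $q=sr$ with $s=p_1\cdots p_i\asymp S$ and $r\asymp R$. These factors vary independently and are always coprime. With
\[
u_r(m,k)=\one_{mk\equiv n_0\,(r)}-r^{-1}\one_{(k,r)=1},
\]
the difference $\one_{mk\equiv n_0\,(q)}-1/q$ equals
\begin{equation}\label{three}
\one_{mk\equiv n_0\,(s)}u_r(m,k)+\frac1r\Bigl(\one_{mk\equiv n_0\,(s)}-\frac1s\Bigr)-\frac1r\one_{mk\equiv n_0\,(s)}\one_{(k,r)>1}.
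\end{equation}

\smallskip\noindent\emph{Step 1. The last two terms of \eqref{three}.}
All prime factors of $q$ exceed $P$, so the third term contributes $\lle H/P$. Expand the second term in characters modulo $s$. The principal character cancels $1/s$, with the same total error. Any other character has conductor $s^*\sim S_1$ with $P\ll S_1\ll S$. Fix $s/s^*$ and absorb the condition $(mk,s/s^*)=1$ into $\alpha$ and $\beta$.

The Mellin transform of $W$ at $it$ is $\ll T^{-1}(1+|t|/T)^{-3}$. Cauchy's inequality and the hybrid large sieve \cite[Theorem 7.1]{Mo} thus give a contribution
\[
\lle\frac{n^{\frac12}}{S_1T}(S_1^2T+M)^{\frac12}(S_1^2T+K)^{\frac12}\ll S_1n^{\frac12}+H\Bigl(\frac TK\Bigr)^{\frac12}+\frac H{S_1}\ll\frac HP.
\]

\smallskip\noindent\emph{Step 2. Dispersion.}
For the first term we apply Cauchy's inequality in $s$ and $m$. As $SMY\asymp H$, it suffices to show that, for $|c(s,r)|\le1$,
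\begin{equation}\label{disp}
\sum_s\sum_{m\in\mathbb Z}\Bigl|\sum_{k,r}c(s,r)\beta_kW(mk)\one_{mk\equiv n_0\,(s)}u_r(m,k)\Bigr|^2\lle HYP^{-\frac12}.
\end{equation}
Expanding the square gives pairs $(k,r_1)$ and $(k+js,r_2)$. The support of $W$ forces $j\ll Y$.

Consider first the terms with $(r_1,r_2)>1$. There are $\lle H$ choices of $s,m,k$, and $\sum_r|u_r(m,k)|\lle1$ whenever $W(mk)\ne0$. For each $p\mid r_1$, the congruence $m(k+js)\equiv n_0\pmod p$ confines $j$ to at most one class modulo $p$. The sum over $j$ and over $r_2\equiv0\pmod p$ is therefore $\lle Y/P$, and these terms contribute $\lle HY/P$.

Now let $(r_1,r_2)=1$ and $D=sr_1r_2$. The summand vanishes unless
\begin{equation}\label{cop}
(k,sr_1)=(k+js,r_2)=1.
\end{equation}
Define $\mu$ modulo $D$ by $\mu k\equiv n_0\pmod{sr_1}$ and $\mu(k+js)\equiv n_0\pmod{r_2}$. Put
\[
\Phi(k)=e\Bigl(\frac{l\mu}D-\frac{l(n-Hy)}{kD}\Bigr)
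\]
if \eqref{cop} holds, and $\Phi(k)=0$ otherwise. By Poisson summation, the sum over $m$ is
\[
\frac H{kD}\sum_{r_1\nmid l,\ r_2\nmid l}\int w(y)\,W\Bigl((n-Hy)\Bigl(1+\frac{js}k\Bigr)\Bigr)\Phi(k)\,dy.
\]
The term $l=0$ is absent, and the factor $W$ does not depend on $l,r_1,r_2$. The terms with $|l|>L$ are negligible, where
\[
L=PSR^2K/H=\Omega^2YP\le\Omega^2P^4.
\]

Let $V$ be the least power of $P$ with $V\ge\min(R,\Omega Y)$. Then
\[
V\le R,\qquad V\le\Omega P^4,\qquad V^2\gg LP.
\]
Write $r_1=t_1v_1$ and $r_2=t_2v_2$, where $v_1,v_2\asymp V$ are formed from the last $\log V/\log P$ primes. We fix $y,s,j,t_1,t_2$ and remove the coefficients $\beta$ by Cauchy's inequality in $k$. Since
\[
\frac H{KSR^2}\cdot SY\Bigl(\frac RV\Bigr)^2=\frac{HY}{KV^2},
\]
the estimate \eqref{disp} will follow from
\begin{equation}\label{second}
\sum_{k\sim K}\Bigl|\sum_{0<|l|\le L}\ \sum_{v_1,v_2}\xi(l,v_1,v_2)\Phi(k)\Bigr|^2\lle KV^4P^{-1}.
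\end{equation}
Here $\xi$ is bounded, is independent of $k$, and vanishes unless $(r_1,r_2)=1$.

\smallskip\noindent\emph{Step 3. Proof of \eqref{second}.}
Expand the square, marking the second set of variables with dashes, and let $\Delta=lv_1'v_2'-l'v_1v_2$. The terms with $\Delta=0$ contribute $\lle KLV^2\ll KV^4/P$. It remains to show that, for $\Delta\ne0$,
\begin{equation}\label{off}
\sum_{k\sim K}\Phi(k)\overline{\Phi'(k)}\lle K/E,\qquad\text{where }E=\Omega^4P^9\ge L^2P.
\end{equation}

The summand is $e(z/k)$ times a product of $p$-periodic factors, one for each prime dividing the squarefree number $\fm=[D,D']$. Here $|z|\le KT_0$ with $T_0\asymp PT$. Let $\fd=(\fm,\Delta)$. We claim that for $p\mid\fm/\fd$ the factor has the form required in Lemma \ref{vdc}, with $b_p\in\{0,js\}$. Indeed, if $p\mid st_1t_2$, then $a_p$ is a unit multiple of $\Delta$. Otherwise $p$ divides exactly one of $v_1,v_2,v_1',v_2'$, because $p\nmid\Delta$. If it divides $v_1v_2$, say, then $a_p$ is a unit multiple of $l$, and $\Delta\equiv lv_1'v_2'\pmod p$ shows that $p\nmid l$.

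We have
\[
\fd\ll LV^2\le Z^4,\qquad\fm/\fd\gg QZ^{-4}\ge Z^{17},\qquad\fm T_0\ll SR^2V^2PT\le\Omega^4P^{12}n/K.
\]
Let $q_2$ be the largest divisor of $\fm/\fd$ not exceeding
\[
Q_2=K^2E^{-4}T_0^{-1}\gg n^{\frac5{12}}\Omega^{-16}P^{-37}\ge Z^{19},
\]
and let $q_1=\fm/q_2$. Either $q_2=\fm/\fd$ or $q_2\gg Q_2/P$. In both cases $q_2\ge E^4$, and
\[
q_1\ll\fd+\fm P/Q_2\ll Z^4+\Omega^{20}P^{49}nK^{-3}\ll Z^{20}P^{-1}.
\]
As $KE^{-2}\gg Z^{20}$, we get $q_1\le KE^{-2}$. Each of the three terms in Lemma \ref{vdc} is now at most $K/E$, which proves \eqref{off}.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T3}.}
Apply Vaughan's identity with both parameters equal to $n^{1/3}$. We obtain $O(\cl^2)$ sums covered by Lemma \ref{bil}, together with functions $\alpha*1$ and $\alpha*\log$ in which $\alpha_d\lle1$ is supported on $d\le n^{1/3}$. For the latter $H/d\ge Qn^{1/7}$, so the terms with $(d,q)=1$ are negligible by Poisson summation. Those with $(d,q)>1$ contribute $\lle\sum H/(dq)\lle H/P$. \qed

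\section{Products in Arithmetic Progressions}
We now discard the notation of section 3. Fix a small $\epsilon>0$ and suppose that
\[
n^{\frac9{10}+\epsilon}\le H\le n^{1-\epsilon},\qquad T=n/H,\qquad R=n^{\epsilon/10}.
\]
A smooth function $f$ of variables $x_i\asymp X_i$ is called \emph{flat} if it is supported in that region and $x^j\partial^jf\ll_j\cl^{B(1+|j|)}$ for each multi-index $j$.

Let $\nu\le\cl^B$ and $(a_0,\nu)=(n-a_0b_0,\nu)=1$. Let $g(a,b)$ be real and flat on $a\asymp U$, $b\asymp V$, where $UV=H$ and $1\ll U\le V\cl^B$. Define
\[
F(y)=\sum_{\substack{ab=y\\a\equiv a_0,\ b\equiv b_0\,(\nu)}}g(a,b),\qquad G_q(y)=\sum_{\substack{a\equiv0\,(q)\\a\equiv a_0\,(\nu)}}\frac{g(a,y/a)}a.
\]
Then $qG_q$ is flat on $y\asymp H$, it vanishes unless $(q,\nu)=1$, and
\[
F(y)=\one_{y\equiv a_0b_0\,(\nu)}\sum_qc_q(y)G_q(y).
\]
Let $\Fs$ be the part of this sum with $q\le R$, and put $\Fb=F-\Fs$. We have
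\begin{equation}\label{sharp}
\Fs(y)=\one_{y\equiv a_0b_0\,(\nu)}\sum_{d\mid y,\ d\le R}G_d^*(y),\qquad G_d^*=d\sum_{q\le R,\ d\mid q}\mu(q/d)G_q.
\end{equation}
The functions $G_d^*$ are flat, so $\Fb(y)\ll\cl^B\tau(y)$.

\begin{lemma}\label{kuz}
Let $(r,s)=1$, $\nu\mid r$ and $h\ne0$, and let $\chi$ be a character modulo $\nu$. Let $\psi$ be flat on $c\asymp C$, and let $b_l\lle1$ be supported on $|l|\asymp N$. Suppose that $1\ll r,s,|h|,C,N\le n^B$, and put $X_1=(|h|N/r)^{1/2}/(sC)$. Then
\begin{multline*}
\sum_lb_l\sum_{(c,r)=1}\chi(c)\psi(c)S(h,\bar rl;sc)\\
\lle sC(rN)^{\frac12}\bigl(1+X_1^{-\frac12}\bigr)\Bigl(1+X_1+\frac{|h|^{\frac14}(h,rs)^{\frac14}}{(rs)^{\frac12}}\Bigr)\Bigl(1+\frac{(N/rs)^{\frac12}}{1+X_1}\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
We may take $h>0$ and fix the sign of $l$. We use the theory of Deshouillers and Iwaniec \cite{DI}, extended to characters by Drappeau \cite{Dr}, as stated in \cite[Theorems 2.3, 2.6 and Lemmas 2.4, 2.7]{To}. The Kuznetsov formula for $\Gamma_0(rs)$ and the cusps $\infty$, $1/s$ evaluates
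\[
\sum_{(c,r)=1}\chi(c)\frac{S(h,\bar rl;sc)}{sc\sqrt r}f\Bigl(\frac{4\pi\sqrt{h|l|}}{sc\sqrt r}\Bigr).
\]
Up to a unimodular factor depending on $l$, this is the sum of $\overline{\rho_\infty(h)}\rho_{1/s}(l)f^*(t)$ over the Maass, holomorphic and Eisenstein spectra. Here $t$ is the spectral parameter or weight, $f^*$ is a Bessel transform, and the normalized Fourier coefficients satisfy, for $t_1\ge1$,
\begin{align*}
\sum_{|t|\le t_1}|\rho_\infty(h)|^2&\ll t_1^2+(nt_1)^\eta\,\frac{h^{\frac12}(h,rs)^{\frac12}}{rs},\\
\sum_{|t|\le t_1}\Bigl|\sum_lb_l\rho_{1/s}(l)\Bigr|^2&\lle\Bigl(t_1^2+\frac N{rs}\Bigr)N.
\end{align*}
If $f$ is supported on $\xi\asymp X_1$ and $f^{(j)}\ll(\kappa/X_1)^j$ with $\kappa\ge1$, then
\[
f^*(t)\lle\kappa^2(1+X_1^{-\frac12})(1+X_1)^{-1}
\]
for all $t$, including exceptional $t$. Moreover $f^*(t)\ll\kappa^2(|t|^{-5/2}+X_1|t|^{-3})$ for $|t|\gg1+X_1$.

Mellin inversion of $c\psi(c)$ reduces our sum to those above with $f(\xi)=\xi^{-iu}f_0(\xi/X_1)$, where $f_0$ is a fixed cut-off. Thus $\kappa=1+|u|$, and $b_l$ is multiplied by $|l|^{iu/2}$. The integration over $u$, including the factor $\kappa^2$, contributes $\lle sC\sqrt r$. The lemma follows from Cauchy's inequality on the range $|t|\ll1+X_1$ and on the dyadic ranges beyond it.
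\end{proof}

The next lemma supplies both our Type I and our Type II information. In the Type II case its bound is of the kind found for the divisor function by Topacogullari \cite[\S3]{To}.

\begin{lemma}\label{ap}
Let $r,s\le n$, with $r,s,\nu$ pairwise coprime. Let $0<|h|\le n^2$ and $X=(|h|/rH)^{1/2}$. Let $\Phi(y,c)$ be flat on $y\asymp H$, $c\asymp C$, where
\[
sC\le n^{\frac45},\qquad sC^2\lle rH+|h|.
\]
Then
\begin{multline}\label{apb}
\sum_{(c,r\nu)=1}\ \sum_{ry\equiv h\,(sc)}\Fb(y)\Phi(y,c)\\
\lle\frac{H(h,s)}{sR}+(rH)^{\frac12}\bigl(1+X^{-\frac12}\bigr)\Bigl(1+X+\frac{|h|^{\frac14}(h,rs)^{\frac14}}{(rs)^{\frac12}}\Bigr).
\end{multline}
The same holds with $c$ restricted to a class modulo $\nu$. If $sC\le n^{2/5}$, the second term may be omitted and no smoothness in $c$ is needed.
\end{lemma}

\begin{proof}
The sum over $y$ is
\[
\frac1{sc}\sum_{m\mid sc}\ \sideset{}{^*}\sum_{t\bmod m}e(-th/m)\sum_y\Fb(y)\Phi(y,c)e(rty/m).
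\]
Put $g_c(a,b)=g(a,b)\Phi(ab,c)$. By Poisson summation in $a$ and $b$ modulo $\nu m$, the innermost sum with $F$ in place of $\Fb$ equals
\begin{equation}\label{vor}
\frac1{\nu^2m}\sum_{l_1,l_2}\hat g_c\Bigl(\frac{l_1}{\nu m},\frac{l_2}{\nu m}\Bigr)e\Bigl(\frac{\bar m(a_0l_1+b_0l_2)}\nu\Bigr)e\Bigl(-\frac{\overline{\nu^2rt}\,l_1l_2}m\Bigr).
\end{equation}
Reversing the summation in $a$, we see that the terms $l_2=0$ add up to
\begin{equation}\label{zero}
\frac1\nu\int G_m(y)\Phi(y,c)\,dy\lle H/m.
\end{equation}
The terms $l_1=0$ are similar. So the part of \eqref{vor} with $l_1l_2=0$ is $\lle H/m$ and is independent of $t$. Since $V\ge n^{9/20}$, the terms $l_2\ne0$ are negligible when $m\ll n^{2/5}$.

With $\Fs$ in place of $\Fb$ we apply Poisson summation in $y$. As $mR\nu\le Hn^{-1/20}$, only $q=m$ survives. Up to a negligible error, the result is the left side of \eqref{zero} if $m\le R$, and zero otherwise. Hence the terms with $l_1l_2=0$ cancel for $m\le R$.

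For $m>R$ the sum over $t$ of these terms produces $c_m(h)$, and $|c_m(h)|\le(h,m)$. Write $m=s_1f$ with $s_1=(m,s)$, so that $f\mid c$. The contribution is
\[
\lle\frac Hs\sum_{s_1\mid s}\ \sum_{f>R/s_1}\frac{(h,s)(h,f)}{s_1f^2}\lle\frac{H(h,s)}{sR}.
\]
This already proves the last assertion of the lemma.

When $l_1l_2\ne0$, the sum over $t$ gives $S(h,\overline{\nu^2r}\,l_1l_2;m)$. Fix $d=sc/m$ and write
\[
s'=\frac s{(s,d)},\qquad c=\frac{c'd}{(s,d)},\qquad m=s'c'\asymp M=\frac{sC}d.
\]
Split $c'$ into reduced classes modulo $\nu$, detected by characters. The first exponential in \eqref{vor} then depends only on $l_1,l_2$. After a smooth dyadic subdivision, $H^{-1}\hat g_c$ is flat in $|l_1|,|l_2|,c'$, and we separate $l_1,l_2$ from $c'$ by Mellin inversion. Only the ranges $|l_1l_2|\asymp N\lle M^2/H$ matter.

Apply Lemma \ref{kuz} with $\nu^2r,s'$ in place of $r,s$. Its bound increases with $N$, so we may take $N=M^2/H$. Then $X_1=X/\nu$ and
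\[
\frac N{rs'}\le\frac{sC^2}{rH}\lle1+X^2,
\]
so the last factor in that bound is $\lle1$. The Kloosterman sums carry weights of size $H/(sCM)$, and
\[
\frac H{sCM}\cdot M(rN)^{\frac12}=\frac{(rH)^{\frac12}}d.
\]
Each $d$ therefore contributes $\lle(s,d)^{1/2}d^{-1}$ times the second term of \eqref{apb}. Summing over $d\ll sC$ completes the proof.
\end{proof}

\section{Type I and Type II Estimates}
As in \cite{BFI,Fo}, we use a preliminary sieve. Let $z=\exp(\cl^{1/2})$, and call an integer \emph{rough} if it has no prime factor below $z$. By Cauchy's inequality and Shiu's theorem \cite{Sh},
\begin{equation}\label{l2}
\sum_x\tau(x)^B|\Fb(n-x)|^2\ll H\cl^B.
\end{equation}
Consequently, from any sum $\sum_xf(x)\Fb(n-x)$ with $f(x)\ll(\cl\tau(x))^B$ we may drop $O(H\cl^Bz^{-\epsilon/10})$ values of $x$, with an error $O(H\cl^{-A})$ for every $A$. This applies to

\smallskip
(a) those $x$ which share with $n$ a prime factor $\ge z$;

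(b) those $x$ with a divisor $d>R$ composed of primes below $z$.

\smallskip\noindent
In (b) we may assume $d\le Rz$, and Rankin's trick gives $\sum1/d\ll\cl^BR^{-1/\log z}=\cl^Bz^{-\epsilon/10}$.

We reduce bilinear sums to shifted convolutions in the manner of Pitt \cite{Pi}.

\begin{lemma}\label{II}
Let $MK\asymp n$ and $n^{1/10}\ll K\ll n^{3/10}$. Suppose that $\alpha_m\ll(\cl\tau(m))^B$, and that $\beta_k\ll(\cl\tau(k))^B$ is supported on rough numbers. Then, for every $A$,
\[
\sum_{m\asymp M}\sum_{k\asymp K}\alpha_m\beta_k\Fb(n-mk)\ll H\cl^{-A}.
\]
\end{lemma}

\begin{proof}
Note that $K/T\gg n^\epsilon$ and $K^3\ll Hn^{-\epsilon}$. By (a) we may assume $(k,n)=1$. We may also fix $k$ modulo $\nu$; a rough $k$ is coprime to $\nu$. By Cauchy's inequality it suffices to prove
\begin{equation}\label{corr}
\sum_{k_1,k_2}\beta_{k_1}\overline{\beta_{k_2}}\sum_{m\in\mathbb Z}\Fb(n-mk_1)\Fb(n-mk_2)\ll\frac{HK\cl^B}{Tz}.
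\end{equation}
Only pairs with $k_1-k_2\ll K/T$ occur. Given $k_1$, there are $O(\cl K/(Tz))$ such $k_2$ with $(k_1,k_2)>1$. These pairs are acceptable by \eqref{l2} and the inequality $|uv|\le|u|^2+|v|^2$.

If $(k_1,k_2)=1$, put $r=k_2$, $s=k_1$ and $h=n(k_2-k_1)$, so that $(h,rs)=1$. The number $y=n-mk_1$ runs over the solutions of $ry\equiv h\pmod s$, and
\[
y_2=n-mk_2=(ry-h)/s\equiv y\pmod\nu.
\]
When $\Fb(y)\ne0$ we therefore have
\[
\Fb(y_2)=\sum_{c\mid y_2,\ c\equiv a_0\,(\nu)}g(c,y_2/c)-\sum_{c\mid y_2,\ c\le R}G_c^*(y_2).
\]
The condition $c\mid y_2$ means $ry\equiv h\pmod{sc}$, and it implies $(c,r)=1$.

We apply Lemma \ref{ap} to the first sum, with $C=U\lle H^{1/2}$, and the last assertion of that lemma to the second. Here $X\asymp(|k_1-k_2|T/K)^{1/2}\ll1$. The sum over $m$ in \eqref{corr} is thus
\[
\lle\frac H{KR}+X^{-\frac12}\Bigl((KH)^{\frac12}+\frac{(KH)^{\frac34}}K\Bigr)\ll\frac HK\bigl(R^{-1}+X^{-\frac12}n^{-\epsilon/4}\bigr).
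\]
The sum of $X^{-1/2}$ over $k_2$ is $O(K/T)$. So the coprime pairs contribute $\lle HK/(TR)$, and \eqref{corr} follows.
\end{proof}

\begin{lemma}\label{flat}
For every $A$ we have $\sum_x\Lambda(x)\Fb(n-x)\ll H\cl^{-A}$.
\end{lemma}

\begin{proof}
We may restrict $x$ to rough numbers. Heath-Brown's identity \cite{HB82} states that, for $x\le n$,
\[
\Lambda(x)=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\sum_{\substack{x=m_1\cdots m_{2j}\\m_{j+1},\dots,m_{2j}\le n^{1/10}}}(\log m_1)\,\mu(m_{j+1})\cdots\mu(m_{2j}).
\]
All the variables are rough. Subdivide them smoothly into dyadic ranges. If some product of their sizes lies in $[n^{1/10},n^{3/10}]$, we use Lemma \ref{II}.

Otherwise the sizes below $n^{1/10}$ have product $N_0<n^{1/10}$. There are one, two or three further variables, each of size exceeding $n^{3/10}$ and so free of the factor $\mu$. Relabel these $m_1,m_2,m_3$, with sizes $M_1\ge M_2\ge M_3$, inserting variables equal to $1$ if necessary. Then
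\[
N_0M_3\ll N_0^{\frac23}n^{\frac13}\le n^{\frac25}.
\]
For $i=1,2$ we detect the roughness of $m_i$ by $\sum\mu(d_i)$, taken over the divisors $d_i$ of $m_i$ composed of primes below $z$. By (b) we may assume $d_i\le R$.

Collect $d_1,d_2,m_3$ and the small variables into one variable $s\ll n^{2/5}R^2$. For each $s$ we are left with $\lle1$ sums
\[
\sum_{m,c}\psi_1(m)\psi_2(c)\Fb(n-scm),
\]
with $\psi_1,\psi_2$ flat and with coefficients $\lle1$. We name the variables so that $c\asymp C$ has the smaller size. Then $sC^2\ll n$ and $sC\ll n^{7/10}R$. The summand vanishes unless $(sc,\nu)=1$. Apply Lemma \ref{ap} with
\[
r=1,\qquad h=n,\qquad X=T^{\frac12},\qquad\Phi(y,c)=\psi_1\Bigl(\frac{n-y}{sc}\Bigr)\psi_2(c)\quad(y\asymp H).
\]
The total is
\[
\lle\sum_{s\ll n^{2/5}R^2}(n,s)\Bigl(\frac H{sR}+n^{\frac12}+\frac{H^{\frac12}n^{\frac14}}{s^{\frac12}}\Bigr)\lle\frac HR+n^{\frac9{10}}R^2+H^{\frac12}n^{\frac9{20}}R\ll\frac HR.\qedhere
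\]
\end{proof}

\section{Application to Theorem \ref{T2}}
Let $\lambda$ be the multiplicative function supported on squarefree numbers with $\lambda(p)=-1$ for $p\mid n$ and $\lambda(p)=1/(p-1)$ otherwise. Then
\begin{equation}\label{lam}
\sum_{q\mid a}\lambda(q)=\one_{(a,n)=1}\frac a{\phi(a)},\qquad|\lambda(q)|\le\frac{(q,n)}{\phi(q)},\qquad\sum_q\frac{\lambda(q)\chi(q)}q=\fS_\chi(n).
\end{equation}

\begin{lemma}\label{asy}
Under the hypotheses of section 4 we have, for every $A$,
\[
\sum_y\Lambda(n-y)F(y)=\frac1{\phi(\nu)}\sum_{\substack{a\equiv a_0\,(\nu)\\(a,n)=1}}\frac a{\phi(a)}\int g(a,b)\,db+O(H\cl^{-A}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{flat} we may replace $F$ by $\Fs$. Bombieri's theorem in short intervals \cite{HI,PPS} gives
\[
\sum_{q\le n^{1/4}}\max_{(l,q)=1}\max_I\Bigl|\sum_{x\in I,\ x\equiv l\,(q)}\Lambda(x)-\frac{|I|}{\phi(q)}\Bigr|\ll H\cl^{-A},
\]
where $I$ runs over the subintervals of $[\frac n2,n]$ of length $O(H)$. Using \eqref{sharp} and partial summation we obtain
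\[
\frac1{\phi(\nu)}\sum_{\substack{d\le R\\(d,n)=1}}\frac1{\phi(d)}\int G_d^*=\frac1{\phi(\nu)}\sum_{q\le R}\lambda(q)\int G_q,
\]
with an acceptable error. Extending the sum to all $q$ costs $\lle H/R$. The first identity in \eqref{lam} now gives the result.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T2}.}
Now $H=n^\theta$. Since $\log p=\cl+O(H/n)$, and higher prime powers contribute $\lle Hn^{-1/2}$, we may count with the weight $\Lambda/\cl$. In each part we discard the initial proportion $\cl^{-A-10}$ of the ranges, smooth their upper ends on the same relative scale, and subdivide dyadically. The errors are trivially acceptable and the resulting weights are flat, so Lemma \ref{asy} applies to each piece. From \eqref{lam} we get, for $1\le u\le n$,
\begin{gather*}
\sum_{\substack{a\le u\\(a,n)=1}}\frac a{\phi(a)}-\fS_1(n)u\lle1,\qquad\sum_{\substack{a\le u\\(a,n)=1}}\frac{\chi_4(a)}{\phi(a)}-\frac\pi4\fS_{\chi_4}(n)\lle\frac1u,\\
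\sum_{\substack{a\le u\\(a,n)=1}}\frac1{\phi(a)}=\fS_1(n)\log u+O\bigl((\log\cl)^2\bigr).
\end{gather*}
Part (i) follows from the first formula and Lemma \ref{asy} with $\nu=1$.

Choose a smooth $\psi$ with $\psi(u)+\psi(1/u)=1$ and $\psi(u)=0$ for $u\ge2$. Then $\tau(y)=2\sum_{a\mid y}\psi(ay^{-1/2})$. Part (iii) follows in the same way from the third formula.

For (ii), let $r(y)$ count the representations $y=u^2+v^2$, and let $2^j\,\|\,y$. Then $r(y)=0$ unless $y\equiv2^j\pmod{2^{j+2}}$, and in that case
\[
r(y)=8\sum_{ab=y}\chi_4(a)\psi\bigl((2^ja/b)^{\frac12}\bigr).
\]
We may discard the terms with $2^j>\cl^{A+10}$. Since $n-y$ is odd, $j=0$ for even $n$ and $j\ge1$ for odd $n$. Apply Lemma \ref{asy} with $\nu=2^{j+2}$, each odd $a_0$, and $b_0\equiv2^j\bar a_0$. For either parity of $n$ the complete sum $\sum_j1/\phi(2^{j+2})$ equals $\frac12$. By the second formula, the main term of $\sum_{y\le H}\Lambda(n-y)r(y)$ is $8\cdot\frac12\cdot\frac\pi4\fS_{\chi_4}(n)H$, as required. \qed

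\section{Proof of Theorem \ref{T1}}
Let $\epsilon$ be a small positive constant, and put
\[
\theta=\tfrac45-3\epsilon,\qquad c=\tfrac25-\epsilon,\qquad\omega=\tfrac1{85},\qquad\beta=\tfrac12-\omega=\tfrac{83}{170}.
\]
We use Theorem \ref{T3} with $n_0=n$, $w\ge0$, $\int w=1$, and $J$ so large that $2^JP\le n^\epsilon$ for large $n$. Let $\sigma=\sum_{q\in\cq}1/q\gg\cl^{-J}$. By that theorem and the prime number theorem in short intervals,
\begin{equation}\label{total}
\sum_{q\in\cq}\ \sum_{p\equiv n\,(q)}W(p)=(1+o(1))\,\sigma H\cl^{-1}.
\end{equation}
Each pair counted here has $n-p=qv$, with $n^\beta\ll v\le n^\beta$ and $(v,n)=1$. Call the pair \emph{bad} if $v=t\ell$ with $\ell>n^c$ prime.

\begin{lemma}\label{bad}
The bad pairs contribute to \eqref{total} at most
\[
\bigl(5\log\tfrac{83}{68}+O(\epsilon)+o(1)\bigr)\sigma H\cl^{-1},
\]
where the implied constant is absolute.
\end{lemma}

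\begin{proof}
\emph{Case 1.} $\ell>n^{\beta-\epsilon}$. Then $t<n^\epsilon$. We fix $q,t$ and apply the upper bound sieve to the primes $\ell$ and $n-qt\ell$ \cite[Theorem 3.12]{HR}. The contribution is
\[
\ll\frac{\sigma H}{\cl^2}\,\frac n{\phi(n)}\sum_{t<n^\epsilon,\ (t,n)=1}\frac1{\phi(t)}\ll\frac{\epsilon\sigma H}\cl.
\]

\emph{Case 2.} $n^c<\ell\le n^{\beta-\epsilon}$. We sieve the numbers $n-qt\ell$, with weights $w(qt\ell/H)$, letting $q,t,\ell$ all vary subject to $(t,n)=1$. Put $D=H^{1/2}n^{-\epsilon}$. Both $qt$ and $\ell$ exceed a fixed power of $n$, and the primes $\ell$ satisfy the Siegel--Walfisz condition. After the usual separation of variables in $w$, the Bombieri--Vinogradov theorem for convolutions \cite[Theorem 0]{BFI} gives, for every $A$,
\[
\sum_{\substack{d\le D\\(d,n)=1}}\Bigl|\sum_{qt\ell\equiv n\,(d)}w\Bigl(\frac{qt\ell}H\Bigr)-\frac1{\phi(d)}\sum_{(qt\ell,d)=1}w\Bigl(\frac{qt\ell}H\Bigr)\Bigr|\ll H\cl^{-A}.
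\]
Moreover
\[
\sum_{(t,nd)=1}w\Bigl(\frac{qt\ell}H\Bigr)=\frac{\phi(nd)}{nd}\,\frac H{q\ell}+O(\tau(nd)).
\]
Summing this error over $q,\ell$, and dropping the condition $(q\ell,d)=1$, costs $\lle H(n^{-\epsilon}+P^{-1})$ in all. The multiples of $d$ therefore have weight $X/d+r_d$, where $\sum_{d\le D,\,(d,n)=1}|r_d|\ll H\cl^{-A}$ and
\[
X=\frac{\phi(n)}n\,\sigma H\sum_{n^c<\ell\le n^{\beta-\epsilon}}\frac1\ell\le\frac{\phi(n)}n\,\sigma H\log\frac\beta c.
\]
Take $A=J+2$ and sift by the primes below $D^{1/2}$ not dividing $n$. The upper bound of the linear sieve \cite[Chapters 11 and 12]{FI} shows that the contribution is at most
\[
(2+o(1))\frac n{\phi(n)}\frac X{\log D}\le\Bigl(\frac{4\log(\beta/c)}{\theta-2\epsilon}+o(1)\Bigr)\frac{\sigma H}\cl.
\]
Since $\beta/c=\frac{83}{68}+O(\epsilon)$, the lemma follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T1}.}
We have $\frac{83}{68}<1.221<e^{1/5}$. For small $\epsilon$, then, \eqref{total} and Lemma \ref{bad} provide a prime $p$ with $n-p=qv\le H$, where $q\in\cq$ and $v$ has no prime factor exceeding $n^c$.

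Multiply together the prime factors of $v$ in decreasing order, and let $v_1$ be the first partial product exceeding $n^{1/10}$. Either $v_1$ is prime or $v_1\le n^{1/5}$, so $v_1\le n^c$. Also $v_2=v/v_1\le n^{\beta-1/10}\le n^c$.

Starting from the pair $v_1,v_2$, we now attach the prime factors of $q$ one at a time, always to the smaller member of the pair. A member that has just been enlarged is at most $(2^JPH)^{1/2}\le n^c$. We finish with $n-p=ab$ and
\[
\max(a,b)\le n^{\frac25-\epsilon}\le p^{\frac25}.
\]
This proves Theorem \ref{T1}. \qed

\medskip
With the classical level $Hn^{-1/2}$ of \cite{HI} in place of Theorem \ref{T3}, the argument of this section gives the exponent $0.408$.

\begin{thebibliography}{99}
\small
\bibitem{Al} L. Alp\"oge, announcement of 20 November 2026, \texttt{alpo.ge/remark.pdf}.
\bibitem{ABL} E. Assing, V. Blomer and J. Li, Uniform Titchmarsh divisor problems, \emph{Adv. Math.} 393 (2021).
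\bibitem{BH} R. Baker and G. Harman, Representing an integer as the sum of a prime and the product of two small factors, arXiv:2011.10859.
\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, Primes in arithmetic progressions to large moduli, \emph{Acta Math.} 156 (1986), 203--251.
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, \emph{Invent. Math.} 70 (1982), 219--288.
\bibitem{Dr} S. Drappeau, Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method, \emph{Proc. London Math. Soc.} 114 (2017), 684--732.
\bibitem{Fo} \'E. Fouvry, Sur le probl\`eme des diviseurs de Titchmarsh, \emph{J. Reine Angew. Math.} 357 (1985), 51--76.
\bibitem{FI} J. B. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.
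\bibitem{HB78} D. R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions, \emph{Invent. Math.} 47 (1978), 149--170.
\bibitem{HB81} D. R. Heath-Brown, Representation of an integer as a prime plus a product of two small factors, \emph{Math. Proc. Cambridge Philos. Soc.} 89 (1981), 29--33.
\bibitem{HB82} D. R. Heath-Brown, Prime numbers in short intervals and a generalized Vaughan identity, \emph{Canad. J. Math.} 34 (1982), 1365--1377.
\bibitem{Ho} C. Hooley, On the representation of a number as the sum of two squares and a prime, \emph{Acta Math.} 97 (1957), 189--210.
\bibitem{HI} M. N. Huxley and H. Iwaniec, Bombieri's theorem in short intervals, \emph{Mathematika} 22 (1975), 188--194.
\bibitem{Li} Yu. V. Linnik, \emph{The Dispersion Method in Binary Additive Problems}, Amer. Math. Soc., 1963.
\bibitem{Ma} K. Matom\"aki, Prime numbers of the form $p=m^2+n^2+1$ in short intervals, \emph{Acta Arith.} 128 (2007), 193--200.
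\bibitem{Mo} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Springer, 1971.
\bibitem{OAI} OpenAI, The Poisson--Dirichlet law for prime predecessors, preprint, 2026.
\bibitem{PPS} A. Perelli, J. Pintz and S. Salerno, Bombieri's theorem in short intervals, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 11 (1984), 529--539.
\bibitem{Pi} N. J. E. Pitt, On an analogue of Titchmarsh's divisor problem for holomorphic cusp forms, \emph{J. Amer. Math. Soc.} 26 (2013), 735--776.
\bibitem{Pol} D. H. J. Polymath, New equidistribution estimates of Zhang type, \emph{Algebra Number Theory} 8 (2014), 2067--2199.
\bibitem{Pom} C. Pomerance, Popular values of Euler's function, \emph{Mathematika} 27 (1980), 84--89.
\bibitem{Sh} P. Shiu, A Brun--Titchmarsh theorem for multiplicative functions, \emph{J. Reine Angew. Math.} 313 (1980), 161--170.
\bibitem{To} B. Topacogullari, On a certain additive divisor problem, \emph{Acta Arith.} 181 (2017); numbering as in arXiv:1512.05770.
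\bibitem{Zh} Y. Zhang, Bounded gaps between primes, \emph{Ann. of Math.} 179 (2014), 1121--1174.
\end{thebibliography}

\end{document}
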